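\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Om}{\Omega}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\sd}{\mathrm{sd}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}

\title{Convergence of the energies for approximations of mean curvature flow with generic initial data}
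\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The variational convergence theorems for the thresholding scheme, the minimising movements scheme and the Allen--Cahn equation assume that the approximate energies converge to the perimeter of the limit. We prove this assumption for two-phase flows with generic initial data, in every dimension, past singularities and without mean convexity. If the initial sets are the sublevel sets of a continuous function, then along a subsequence it holds, for both schemes, at all but countably many levels of finite perimeter. Anisotropies are allowed, and they may be crystalline for minimising movements. The same is true of the Allen--Cahn equation at the regular levels of a smooth function. For the two schemes we also show that the energy of the level-set function converges uniformly in time. The proof rests on a new monotonicity formula; the uniform-in-time convergence also uses two lemmas of Droniou and Eymard.
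\end{abstract}

\section{Introduction}

\subsection{Motivation}

A family of sets $E(t)$ moves by mean curvature if
\begin{equation}\label{mcf}
V=-H\quad\text{on }\partial E(t),
\end{equation}
where $V$ is the outward normal velocity and $H$ the sum of the principal curvatures. Three approximations of this flow are in common use.
\begin{enumerate}
\item The thresholding scheme \cite{MBO} convolves the indicator function of the set with a kernel and keeps the points where the result exceeds $1/2$.
\item The minimising movements scheme \cite{ATW,LS} minimises, at each step, the perimeter plus a penalisation of the displacement.
\item The Allen--Cahn equation replaces the boundary with a thin transition layer.
\end{enumerate}
Each of them dissipates an energy that approximates the perimeter $P$ (for thresholding this is shown in \cite{EO}).

Their convergence to the level-set solution of \eqref{mcf} is classical \cite{Ev,BG,Ch,CMNP,ESS,BSS}. It locates the interface, but says nothing about its area or its normal. The variational theory gives this information and produces distributional solutions. It was developed by Luckhaus and Sturzenhecker \cite{LS} for minimising movements (see \cite{CDM} for anisotropic flows), by Laux and Otto \cite{LO1,LO2} for thresholding, and by Laux and Simon \cite{LSi} for the Allen--Cahn equation. All these theorems are conditional. If $e_k(t)$ is the energy of the $k$-th approximation and $E(t)$ is the limit, they assume that
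\begin{equation}\label{EC}
\lim_{k\to\infty}\int_0^T e_k(t)\dd t=\int_0^T P(E(t))\dd t .
\end{equation}
The a priori estimates only give a lower bound on the left-hand side. They do not prevent several sheets of the approximate interface from piling up and leaving no trace in the limit set. For the Allen--Cahn equation the limit energy is a Brakke flow \cite{Il} with integer multiplicity \cite{To}, and \eqref{EC} amounts to this multiplicity being one.

To our knowledge, \eqref{EC} has been verified in two situations. The first is when the limit flow is smooth, see for example \cite{FLS}. The second is for mean convex, outward minimising initial sets, treated by De Philippis and Laux \cite{DPL} and Chambolle and Novaga \cite{CN} for minimising movements, and by Fuchs and Laux \cite{FL} for thresholding.

The work closest to ours concerns a different approximation. Evans and Spruck \cite{ES4} proved an $L^1$ bound on the curvature for the viscous regularisation of the level-set equation, with smooth well-prepared data. They deduced by compensated compactness that the total variations converge. Ullrich and Laux \cite{UL} used this to show that almost every level set is a distributional solution. The bound is obtained by differentiating the regularised equation, and it gives no information on the three approximations above.

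The aim of this article is to prove \eqref{EC} for all three, with generic initial data. In a nested family of initial sets we exclude only countably many members, as one already must in order to rule out fattening. No condition on the dimension or on the singularities is needed. We do not prove \eqref{EC} for every initial set, and we do not treat multiphase flows.

\medskip

Section \ref{sec:hyp} lists the hypotheses, and Section \ref{sec:ideas} outlines the argument. In Section \ref{sec:schemes} we describe a class of schemes that contains thresholding and minimising movements, and we state the main results. Section \ref{sec:prelim} gives a compactness lemma and checks that the two schemes belong to the class. The convergence theorems are proved in Section \ref{sec:proofs}. Section \ref{sec:AC} deals with the Allen--Cahn equation. Three general lemmas on sequences of functions are gathered in the appendix.

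\subsection{Hypotheses and weak sense for the continuous problem}\label{sec:hyp}

We assume throughout that
\begin{subequations}\label{hyp}
\begin{align}
&\Om\text{ is a flat torus of dimension $d\ge2$ or }\Om=\R^d,\text{ and }T>0,\\
&\sigma\text{ is a norm on }\R^d,\\
&g:\Om\to\R\text{ is continuous and, if $\Om=\R^d$, equal to $\max g$ outside a ball.}
\end{align}
\end{subequations}
The initial sets are $E_s=\{g<s\}$, $s\in\R$. For instance, a truncated signed distance function $g$ gives the sets parallel to a given one. Functions and sets are identified when they agree almost everywhere.

For $v\in L^\infty(\Om)$ we set $\TV_\sigma(v)=\int_\Om\sigma(\mathrm dDv/\mathrm d|Dv|)\dd|Dv|$ if $Dv$ is a finite measure, and $\TV_\sigma(v)=\infty$ otherwise. We write $P_\sigma(E)=\TV_\sigma(\one_E)$ and drop the index when $\sigma$ is the Euclidean norm. Recall that $\TV_\sigma$ is lower semicontinuous in $L^1_{\rm loc}$, satisfies the coarea formula and does not increase under mollification. Recall also that $P_\sigma(E\cap F)+P_\sigma(E\cup F)\le P_\sigma(E)+P_\sigma(F)$.

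On the torus, a family $E(t)$ with $\int_0^TP(E(t))\dd t<\infty$ is a \emph{distributional solution} of $V=-H/2$ starting from $E^0$ if there is $V\in L^2(\mathcal H^{d-1}\llcorner\partial^*E(t)\dd t)$ such that
\begin{equation}\label{weak}
\begin{gathered}
\int_0^T\!\!\int_{\partial^*E(t)}\big(\dv\,\xi-\nu\cdot(\nabla\xi)\nu+2V\,\xi\cdot\nu\big)\dd\mathcal H^{d-1}\dd t=0,\\
\int_0^T\!\!\int_{E(t)}\partial_t\zeta\dd x\dd t+\int_{E^0}\zeta(\cdot,0)\dd x=-\int_0^T\!\!\int_{\partial^*E(t)}V\zeta\dd\mathcal H^{d-1}\dd t
\end{gathered}
\end{equation}
for all smooth $\xi$ compactly supported in $\Om\times(0,T)$ and $\zeta$ compactly supported in $\Om\times[0,T)$. Here $\nu$ is the outer normal. The factor $1/2$ is the time scale of thresholding with the standard Gaussian.

\subsection{General ideas for the convergence of the energies}\label{sec:ideas}

Droniou and Eymard \cite{DE} prove strong, uniform-in-time convergence of schemes for degenerate parabolic equations without any regularity of the solution. They first obtain uniform-in-time convergence in a weaker topology, from an Ascoli--Arzel\`a theorem for discontinuous functions. They then take times $t_k\to t$ and compare the energy lost by the scheme with the energy lost by the limit. This bounds the upper limit of a convex energy at $t_k$ by the energy of the limit at $t$. Lower semicontinuity gives the opposite bound, and convergence along all such sequences of times is uniform convergence.

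Our proof of uniform-in-time convergence uses two of their lemmas and has a similar outline, with the total variation as the energy and the uniform topology as the weaker topology. The comparison in \cite{DE} relies on an energy identity for the limit, which is not available for mean curvature flow. We compare instead with the loss of the relaxed energy
\[
\TV^\delta(v)=\inf\{\TV(w):\|w-v\|_\infty\le\delta\}.
\]
Consider minimising movements, and let $u_k(t)$ be the function whose sublevel sets are the approximations issued from the sets $E_s$. Our main estimate is
\begin{equation}\label{idea}
\TV(u_k(t))-\TV(g)\le\TV^\delta(u_k(t))-\TV^\delta(g).
\end{equation}
If $u_k\to u$ uniformly and $t_k\to t$, then $u(t)$ is eventually a competitor for $\TV^\delta(u_k(t_k))$. Hence
\[
\limsup_{k\to\infty}\TV(u_k(t_k))\le\TV(u(t))+\TV(g)-\TV^\delta(g),
\]
and the last difference tends to $0$ with $\delta$ by lower semicontinuity.

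To study single sets, we apply \eqref{idea} with $\delta=1$ to the integer-valued function built from finitely many levels. If these levels are close together and have almost the same initial perimeter, only a bounded number of them can hide a given amount of energy. This yields a countable exceptional set.

\begin{remark}
Formally, $(\TV(v)-\TV^\delta(v))/\delta$ tends to $\int|\dv(\nabla v/|\nabla v|)|$ as $\delta\to0$. Thus \eqref{idea} is a derivative-free counterpart of the curvature bound of \cite{ES4}. It can also be read as a two-sided, quantitative form of the outward minimality used in \cite{DPL,CN,FL}.
\end{remark}

\section{Variational discretisations and schemes}\label{sec:schemes}

\subsection{Definitions}

On the torus every measurable set is called \emph{admissible}. In $\R^d$ the admissible sets are the bounded measurable sets and $\R^d$ itself. We write $E^c=\Om\setminus E$.

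Thresholding requires an energy that involves two consecutive iterates. We therefore work on $\wh\Om=\Om\times\{0,1\}$, whose functions and subsets are pairs of functions and subsets of $\Om$. We set $\wh v=(v,v)$ and $\wh E=(E,E)$.

\begin{definition}[Variational discretisation]\label{def:disc}
A variational discretisation $\cD$ consists of
\begin{enumerate}
\item a time step $h>0$;
\item for each admissible set $E$, a non-empty family $\cT(E)$ of admissible sets, with $\cT(\emptyset)=\{\emptyset\}$ and $\cT(\Om)=\{\Om\}$;
\item a functional $J:L^\infty(\wh\Om)\to[0,\infty]$ that vanishes on constants and satisfies
\begin{equation}\label{coarea}
J(U)=\int_\R\Phi(\{U<r\})\dd r,\qquad\text{where }\Phi(S)=J(\one_{\wh\Om\setminus S});
\end{equation}
\item indices $a_n,b_n\in\{n-1,n\}$ for $n\ge1$, with $a_0=b_0=0$.
\end{enumerate}
A \emph{trajectory} is a sequence $(E^n)_{n\ge0}$ with $E^{n+1}\in\cT(E^n)$. Its \emph{states} are the sets $S^n=(E^{a_n},E^{b_n})\subset\wh\Om$. The \emph{energy} of a set $E$ is $\cE(E)=\Phi(\wh E)$.
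\end{definition}

\begin{example}[Thresholding]\label{ex:MBO}
Let $K$ be a continuous even probability density on $\R^d$ with non-negative Fourier transform, such that $K(z)\le C(1+|z|)^{-d-\alpha}$ for some $\alpha>1$. Set $K_h=h^{-d/2}K(\cdot/\sqrt h)$ and $\sigma(p)=\frac12\int K(z)|z\cdot p|\dd z$. The only element of $\cT(E)$ is $\{K_h*\one_E>1/2\}$, and
\[
J(v,v')=\frac1{2\sqrt h}\int_\Om\int_{\R^d}K(z)\,|v(x+\sqrt hz)-v'(x)|\dd z\dd x .
\]
For $n\ge1$ we take $S^n=(E^n,E^{n-1})$ if $n$ is even and $S^n=(E^{n-1},E^n)$ if $n$ is odd. Then $\cE(E)=h^{-1/2}\int_{E^c}K_h*\one_E$ is the energy of \cite{EO,LO1}. The use of a two-step energy for symmetric threshold dynamics goes back to Goles and Olivos \cite{GO}.
\end{example}

The \emph{support} $[E]$ of a set $E$ is the closed set of points all of whose neighbourhoods meet $E$ in positive measure. Note that $[E]\cup[E^c]=\Om$.

\begin{example}[Minimising movements]\label{ex:ATW}
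Let $\sigma$ and $\psi$ be any two norms, and let $\dist_\psi$ be the distance induced by $\psi$. For $E\ne\emptyset,\Om$ set $\sd_E=\dist_\psi(\cdot,[E])-\dist_\psi(\cdot,[E^c])$. Then $\cT(E)$ is the set of minimisers, among bounded measurable sets, of
\begin{equation}\label{ATW}
F\mapsto P_\sigma(F)+\frac1h\int_{F\triangle E}|\sd_E|\dd x=P_\sigma(F)+\frac1h\int_F\sd_E\dd x+\text{constant}.
\end{equation}
We take $J(v,v')=\frac12(\TV_\sigma(v)+\TV_\sigma(v'))$ and $S^n=\wh{E^n}$, so that $\cE=P_\sigma$.
\end{example}

\subsection{Properties of variational discretisations}\label{sec:prop}

The proofs use five properties. The first three concern one discretisation and the last two a sequence. We set $T_\delta(r)=\max(-\delta,\min(r,\delta))$.

\begin{definition}[Exchange]
$\cD$ has the exchange property if, for all $U,V\in L^\infty(\wh\Om)$ and $\delta>0$,
\begin{equation}\label{exch}
J(U+T_\delta(V-U))+J(V-T_\delta(V-U))\le J(U)+J(V).
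\end{equation}
\end{definition}

This is a case of the inequality used by B\'enilan and Crandall \cite{BC} in the theory of completely accretive operators.

\begin{definition}[Descent]
$\cD$ has the descent property if, for every trajectory and every $n$, we have $\cE(E^n)\le\Phi(S^n)$ and
\begin{equation}\label{desc}
\Phi(S^{n+1})\le\Phi(W)\qquad\text{whenever }S^n\cap S^{n+1}\subset W\subset S^n\cup S^{n+1}.
\end{equation}
\end{definition}

\begin{definition}[Monotonicity]
For $r>0$, write $E\prec_rE'$ if $E+y\subset E'$ for all $|y|<r$. $\cD$ is monotone if $E\prec_rE'$ implies $F\prec_rF'$ for all $F\in\cT(E)$ and $F'\in\cT(E')$. When $\Om=\R^d$, we also require that a closed ball containing $E$ contains every $F\in\cT(E)$.
\end{definition}

\begin{definition}[Finite speed]
A sequence $(\cD_k)$ has finite speed if for each $r>0$ there is $\tau>0$ such that the following holds for all $k$, all trajectories of $\cD_k$, all $x\in\Om$ and all $n\le\tau/h_k$. If $E^0$ contains $B(x,r)$, then $E^n$ contains a neighbourhood of $x$; and the same is true for the complements.
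\end{definition}

\begin{definition}[Consistency]
A sequence $(\cD_k)$ is consistent if $h_k\to0$, if $J_k(\wh v)\le\TV_\sigma(v)$ for all $k$ and $v\in L^\infty(\Om)$, and if, along any subsequence,
\begin{equation}\label{liminf}
V_k\to\wh v\text{ in }L^1_{\rm loc}(\wh\Om)\quad\Longrightarrow\quad\liminf_{k\to\infty}J_k(V_k)\ge\TV_\sigma(v).
\end{equation}
\end{definition}

A sequence with these five properties is called \emph{regular}.

\begin{proposition}\label{prop:ex}
For any $h_k\to0$, Examples \ref{ex:MBO} and \ref{ex:ATW} give regular sequences of variational discretisations.
\end{proposition}

\subsection{Main results}

We assume \eqref{hyp} and take a regular sequence $(\cD_k)$. For each $k$ and $s$, let $(E^n_{k,s})_n$ be any trajectory of $\cD_k$ starting from $E_s$, with states $S^n_{k,s}$. The approximate level-set functions are
\[
u_k^n(x)=\inf\{s\in\R: x\in[E^n_{k,s}]\}.
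\]
A time $t$ in place of the superscript stands for $n=\lfloor t/h_k\rfloor$, as in $u_k(t)$ or $E_{k,s}(t)$.

The first theorem is of a classical kind and provides the weaker convergence.

\begin{theorem}[Convergence of the level-set functions]\label{th:weak}
The functions $u_k^n$ are continuous, $u_k^0=g$, and
\begin{equation}\label{levels}
\{u_k^n<s\}\subset E^n_{k,s}\subset\{u_k^n\le s\}.
\end{equation}
A subsequence of $(u_k)$ converges uniformly on $\Om\times[0,T]$ to a continuous function $u$.
\end{theorem}

\begin{remark}\label{rem:visc}
For the standard Gaussian kernel, $u$ is the viscosity solution of $\partial_tu=\frac12|\nabla u|\,\dv(\nabla u/|\nabla u|)$ with $u(0)=g$ \cite{Ev,BG}, so the whole sequence converges. For minimising movements the limit is identified in \cite{Ch,CMNP}. The next two theorems do not use these facts.
\end{remark}

\begin{theorem}[Uniform-in-time convergence of the energy]\label{th:unif}
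Assume that $u_k\to u$ uniformly and that $\TV_\sigma(g)<\infty$. Then $t\mapsto\TV_\sigma(u(t))$ is continuous on $[0,T]$, and
\[
\sup_{t\in[0,T]}\Big|\int_\R\cE_k(E_{k,s}(t))\dd s-\TV_\sigma(u(t))\Big|\to0 .
\]
\end{theorem}

Our main result establishes \eqref{EC} for the individual sets.

\begin{theorem}[Convergence of the energies for generic sets]\label{th:sets}
Assume that $u_k\to u$ uniformly. There are a subsequence and a countable set $\mathcal N\subset\R$ such that, for every $s\notin\mathcal N$ with $P_\sigma(E_s)<\infty$, the indicator function of $E_{k,s}(t)$ converges to that of $\{u<s\}$ in $L^1(\Om\times(0,T))$, and
\begin{equation}\label{main}
\int_0^T\big|\cE_k(E_{k,s}(t))-P_\sigma(\{u(t)<s\})\big|\dd t\to0 .
\end{equation}
\end{theorem}

\begin{remark}
The set $\mathcal N$ may depend on the subsequence. No extraction is needed if $s$ is drawn at random from a non-atomic law carried by the levels of finite perimeter. Indeed, every subsequence then has a further one along which \eqref{main} holds almost surely, so \eqref{main} holds in probability. (Measurability in $s$ follows from \eqref{levels}.)
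\end{remark}

The conditional theorems of the introduction now apply to generic data, each under its other hypotheses. We spell out one case.

\begin{corollary}[Distributional solutions]\label{cor:BV}
Let $\Om$ be a torus, let $g$ be continuous, and let $u$ be the viscosity solution of Remark \ref{rem:visc}. For all but countably many $s$ with $P(E_s)<\infty$, the sets $\{u(t)<s\}$ satisfy \eqref{weak} with $E^0=E_s$.
\end{corollary}

\begin{proof}
We use the main theorem of \cite{LO1}, for two phases. It states that if the Gaussian thresholding scheme starts from a set of finite perimeter, converges in $L^1(\Om\times(0,T))$ to $E(t)$, and satisfies $\int_0^T\cE_k\dd t\to(2\pi)^{-1/2}\int_0^TP(E(t))\dd t$, then $E(t)$ satisfies \eqref{weak}. For this kernel $\sigma=(2\pi)^{-1/2}|\cdot|$, so Theorem \ref{th:sets} supplies the hypotheses.
\end{proof}

In \cite{UL} this conclusion is obtained for almost every level of a smooth well-prepared function.

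\section{Preliminaries}\label{sec:prelim}

\subsection{Uniform-in-time compactness}

\begin{lemma}\label{lem:supp}
If $E\prec_rE'$, the Euclidean distance between $[E]$ and $[E'^c]$ is at least $r$.
\end{lemma}

\begin{proof}
Otherwise there are small balls $B$ and $B'$ with $|E\cap B|>0$, $|B'\setminus E'|>0$ and $|x-x'|<r$ on $B\times B'$. Fubini's theorem gives $\int_{|y|<r}|(E+y)\setminus E'|\dd y\ge|E\cap B|\,|B'\setminus E'|>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:weak}]
We omit the index $k$ until the last paragraph. Let $\omega$ be the modulus of continuity of $g$. If $s'>s+\omega(r)$ then $E_s\prec_rE_{s'}$, and monotonicity gives $E_s^n\prec_rE^n_{s'}$ for all $n$. By Lemma \ref{lem:supp}, every point at distance less than $r$ from $[E^n_s]$ then has a neighbourhood contained in $E^n_{s'}$.

It follows that $[E_s^n]$ increases with $s$, that $|u^n(x)-u^n(x')|\le\omega(r)$ if $|x-x'|<r$, and that $\{u^n<s\}\subset E^n_s$. The other inclusion in \eqref{levels} holds because $E^n_s\subset[E^n_s]$. Clearly $u^0=g$ and $\min g\le u^n\le\max g$. If $\Om=\R^d$, then $u^n=\max g$ outside a fixed ball. So all the $u^n$ lie in one compact set of bounded continuous functions.

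Let $\eta>0$, choose $r$ with $\omega(r)<\eta$, and take $\tau$ from the finite speed property. By \eqref{levels}, the ball $B(x,r)$ is contained in $E^n_s$ for $s=u^n(x)+2\eta$, and is disjoint from it for $s=u^n(x)-2\eta$. If $0\le(n'-n)h\le\tau$, the same is true at step $n'$ for a neighbourhood of $x$. Hence $|u^{n'}(x)-u^n(x)|\le2\eta$.

We have shown that $\|u_k^{n'}-u_k^n\|_\infty\le\varpi(|n'-n|h_k)$, for a non-decreasing function $\varpi$ that is independent of $k$ and tends to $0$ at $0$. Therefore
\[
\|u_k(t')-u_k(t)\|_\infty\le\varpi(2|t'-t|)+\varpi(2h_k),
\]
and Lemma \ref{lem:ascoli} applies.
\end{proof}

\subsection{Proof of Proposition \ref{prop:ex}}

The comparison and barrier arguments below are standard \cite{Ev,Ch,CMNP}, and so are the bounds on the thresholding energy \cite{EO}. We include them because we need them in a specific form. In both examples \eqref{coarea} is the usual coarea formula.

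\subsubsection*{Thresholding}

\emph{Exchange.} Take two points of $\wh\Om$, and let $p$ and $q$ be the increments of $U$ and $V$ between them. Since $T_\delta$ is non-decreasing and $1$-Lipschitz, the increment of $T_\delta(V-U)$ is $\lambda(q-p)$ for some $\lambda\in[0,1]$. By convexity,
\[
|p+\lambda(q-p)|+|q-\lambda(q-p)|\le|p|+|q|.
\]
Integration gives \eqref{exch}.

\emph{Descent.} The function $\Phi$ is symmetric in its two components, and
\[
\Phi(F,E)=\frac1{2\sqrt h}\int_\Om\big[\one_F(1-K_h*\one_E)+\one_{F^c}\,K_h*\one_E\big]\dd x .
\]
The set $F=\{K_h*\one_E>1/2\}$ minimises the integrand at every point. The states $S^n$ and $S^{n+1}$ have $E^n$ as the same component, and so does any $W$ in \eqref{desc}. This proves \eqref{desc}. It also gives $\Phi(S^n)\le\cE(E^{n-1})$ for $n\ge1$. With $f=\one_{E^n}-\one_{E^{n-1}}$, the sign of the Fourier transform of $K$ yields
\[
2\Phi(S^n)-\cE(E^n)-\cE(E^{n-1})=\frac1{\sqrt h}\int_\Om f\,K_h*f\dd x\ge0 .
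\]
Hence $\cE(E^n)\le\Phi(S^n)$. For $n=0$ there is equality.

\emph{Monotonicity.} The scheme preserves inclusions and commutes with translations. If $\Om=\R^d$ and $x$ is outside a closed ball containing $E$, then $E$ lies in a half-space whose boundary passes through $x$. So $K_h*\one_E(x)\le1/2$.

\emph{Finite speed.} We claim that there is $A\ge4$, depending only on $K$, such that $B(0,R)\subset E$ and $0<|x|^2<R^2-Ah$ imply $K_h*\one_E(x)>1/2$. Set $e=x/|x|$ and $\lambda=\sqrt h/|x|$. The point $x+\sqrt hz$ is in $B(0,R)$ whenever
\[
e\cdot z\le\tfrac\lambda2(A-|z|^2).
\]
We compare this region with the half-space $\{e\cdot z\le0\}$, which has mass $1/2$ for $K$. Outside the half-space, the region contains $\{0<e\cdot z\le\lambda,\ |z|^2\le2\}$. This set has mass at least $c\min(1,\lambda)$, because $K$ is continuous and $K(0)=\max K>0$. The part of the half-space that the region misses lies in $\{|z|^2>A,\ |e\cdot z|\le\lambda|z|^2\}$. Its mass is at most
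\[
C\int_{\sqrt A}^\infty\rho^{-1-\alpha}\min(1,\lambda\rho)\dd\rho\le C\min(1,\lambda)A^{(1-\alpha)/2}.
\]
The claim follows for large $A$. By iteration, $B(x,r)\subset E^0$ implies $B(x,r/2)\subset E^n$ for $nh\le3r^2/(4A)$. The complements are handled in the same way, since $(E^{n+1})^c\supset\{K_h*\one_{(E^n)^c}>1/2\}$.

\emph{Consistency.} The bound $\|v(\cdot+\sqrt hz)-v\|_{L^1}\le\sqrt h\,|z\cdot Dv|(\Om)$ gives $J(\wh v)\le\TV_\sigma(v)$. Since $K$ is even, the triangle inequality gives
\[
J(v,v')\ge\frac12\int_{\R^d}K(z)\Big\|\frac{v(\cdot+\sqrt hz)-v(\cdot-\sqrt hz)}{2\sqrt h}\Big\|_{L^1(\Om)}\dd z .
\]
Along the sequence in \eqref{liminf}, these difference quotients converge to $z\cdot Dv$ as distributions. Fatou's lemma then gives $\liminf J_k(V_k)\ge\frac12\int K(z)|z\cdot Dv|(\Om)\dd z=\TV_\sigma(v)$.

\subsubsection*{Minimising movements}

If $\Om=\R^d$ and $E$ lies in a closed ball $B$, then $\sd_E>0$ outside $B$. Moreover $P_\sigma(F\cap B)\le P_\sigma(F)$ for bounded $F$, as $B$ is convex. So we may minimise among subsets of $B$, and all minimisers lie in $B$. On either domain, minimisers exist by the direct method. Consistency is the lower semicontinuity of $\TV_\sigma$.

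\emph{Exchange.} If $v$ and $w$ are smooth, the gradients of $v+T_\delta(w-v)$ and $w-T_\delta(w-v)$ are, at almost every point, $\nabla v$ and $\nabla w$ in some order. So \eqref{exch} holds with equality. The general case follows by mollification and lower semicontinuity.

\emph{Descent.} Let $F\in\cT(E)$ and $E\cap F\subset W\subset E\cup F$. Then $W\triangle E\subset F\triangle E$, so minimality in \eqref{ATW} gives $P_\sigma(F)\le P_\sigma(W)$.

\emph{Monotonicity.} Let $E\prec_rE'$. We may assume that neither set is $\emptyset$ or $\Om$. By Lemma \ref{lem:supp}, $[E]$ and $[E'^c]$ are disjoint. Thus $[E]$ lies in the interior of $[E']$, and $[E'^c]$ lies in the interior of $[E^c]$. Consequently
\[
\dist_\psi(x,[E'])\le\dist_\psi(x,[E]),\qquad\dist_\psi(x,[E^c])\le\dist_\psi(x,[E'^c]).
\]
The first inequality is strict if $x\notin[E]$, and the second if $x\notin[E'^c]$. Hence $\sd_{E'}<\sd_E$ everywhere.

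Let $F\in\cT(E)$ and $F'\in\cT(E')$. Compare $F$ with $F\cap F'$ and $F'$ with $F\cup F'$ in \eqref{ATW}, and add the two inequalities. This gives $\int_{F\setminus F'}(\sd_E-\sd_{E'})\le0$, so $F\subset F'$. For $|y|<r$ we can apply this to $E+y\prec_{r-|y|}E'$, and we obtain $F\prec_rF'$.

\emph{Finite speed.} Let $\sigma^\circ$ be the dual norm and $\cW_\rho=\{y:\sigma^\circ(y-x)\le\rho\}$. On the torus we only use radii small enough for these sets to be embedded. The divergence theorem for the field $(y-x)/\rho$ gives $P_\sigma(G)\ge d|G|/\rho$ for all $G\subset\cW_\rho$, with equality for $G=\cW_\rho$. Therefore
\[
P_\sigma(F\cup\cW_\rho)-P_\sigma(F)\le P_\sigma(\cW_\rho)-P_\sigma(F\cap\cW_\rho)\le\frac d\rho|\cW_\rho\setminus F| .
\]
Suppose that $\cW_R\subset E\ne\Om$ and $\rho<R$. Then $\sd_E\le-c(R-\rho)$ on $\cW_\rho$, with $c>0$ depending only on $\sigma$ and $\psi$. Comparing $F\in\cT(E)$ with $F\cup\cW_\rho$, we find $\cW_\rho\subset F$ as soon as $c(R-\rho)/h>d/\rho$. This is the case if $\rho^2=R^2-Ah\ge R^2/4$ with $A=4d/c$, since then $R-\rho\ge Ah/(3\rho)$. By iteration, $\cW_R\subset E^0$ implies $\cW_{R/2}\subset E^n$ for $nh\le3R^2/(4A)$. For the complements, use the competitor $F\setminus\cW_\rho$. \qed

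\section{Proof of the convergence theorems}\label{sec:proofs}

\subsection{The monotonicity formula}

For $\delta>0$ and $U\in L^\infty(\wh\Om)$ we set
\[
J^\delta(U)=\inf\{J(V):\|V-U\|_\infty\le\delta\}.
\]

\begin{lemma}\label{lem:mono}
Let $\cD$ have the exchange and descent properties. Let $(U^n)_{n\ge0}$ be a sequence in $L^\infty(\wh\Om)$ with $J(U^0)<\infty$. Assume that, for almost every $r$, the sets $\{U^n<r\}$ are the states of a trajectory. Then $J(U^n)$ and $J(U^n)-J^\delta(U^n)$ are non-increasing in $n$. In particular,
\begin{equation}\label{mono}
J(U^n)\le J(V)+J(U^0)-J^\delta(U^0)\qquad\text{whenever }\|V-U^n\|_\infty\le\delta .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that a function $W$ lies between $U^n$ and $U^{n+1}$ at almost every point. Then $\{W<r\}$ contains the intersection of $\{U^n<r\}$ and $\{U^{n+1}<r\}$, and is contained in their union. Integrating \eqref{desc} in $r$ gives
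\begin{equation}\label{between}
J(U^{n+1})\le J(W).
\end{equation}
The choice $W=U^n$ shows that $J(U^n)$ is non-increasing, hence finite.

Now let $\|V-U^{n+1}\|_\infty\le\delta$, and set
\[
V'=U^n+T_\delta(V-U^n),\qquad W=V-T_\delta(V-U^n).
\]
Then $\|V'-U^n\|_\infty\le\delta$. At each point, $W$ is the projection of $U^n$ on the interval $[V-\delta,V+\delta]$. This interval contains $U^{n+1}$, so $W$ lies between $U^n$ and $U^{n+1}$. By \eqref{between} and \eqref{exch},
\[
J^\delta(U^n)+J(U^{n+1})\le J(V')+J(W)\le J(U^n)+J(V).
\]
Taking the infimum over $V$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:unif}}

Set $U_k^n=(u_k^{a_n},u_k^{b_n})$, with the indices of $\cD_k$. Since $u_k\to u$ uniformly, $u$ is uniformly continuous and $h_k\to0$, we have
\begin{equation}\label{Uconv}
\sup_{t\in[0,T]}\|U_k(t)-\wh{u(t)}\|_\infty\to0 .
\end{equation}
For fixed $k$ and all but countably many $s$, all the sets $\{u_k^n=s\}$ are negligible. For such $s$, \eqref{levels} gives $\{u_k^n<s\}=E^n_{k,s}$ and $\{U_k^n<s\}=S^n_{k,s}$. So Lemma \ref{lem:mono} applies to $(U_k^n)_n$. By \eqref{coarea} and the descent property,
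\[
f_k(t):=\int_\R\cE_k(E_{k,s}(t))\dd s=J_k(\wh{u_k(t)})\le J_k(U_k(t)).
\]

Let $t_k\to t$ in $[0,T]$. Then $u_k(t_k)\to u(t)$ uniformly, and \eqref{liminf} gives
\[
\liminf_{k\to\infty}f_k(t_k)\ge\TV_\sigma(u(t)).
\]
As $f_k\le J_k(\wh g)\le\TV_\sigma(g)$, the right-hand side is finite.

Fix $\delta>0$. By \eqref{Uconv} we may take $V=\wh{u(t)}$ in \eqref{mono} at time $t_k$, for large $k$. With consistency, this gives
\begin{equation}\label{limsup}
\limsup_{k\to\infty}f_k(t_k)\le\TV_\sigma(u(t))+\TV_\sigma(g)-\liminf_{k\to\infty}J_k^\delta(\wh g).
\end{equation}
We have $\sup_{\delta>0}\liminf_kJ_k^\delta(\wh g)\ge\TV_\sigma(g)$. If not, there would be $c<\TV_\sigma(g)$, an increasing sequence $(k_\ell)$ and functions $V_\ell$ with $\|V_\ell-\wh g\|_\infty\le1/\ell$ and $J_{k_\ell}(V_\ell)\le c$. This contradicts \eqref{liminf}.

Thus \eqref{limsup} yields $f_k(t_k)\to\TV_\sigma(u(t))$, and Lemma \ref{lem:seq} concludes the proof. \qed

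\subsection{Proof of Theorem \ref{th:sets}}\label{sec:sets}

\textbf{Step 1}: reduction to an upper bound.

Let $\Sigma$ be the set of $s$ such that $P_\sigma(E_s)<\infty$, $\{g=s\}$ is negligible in $\Om$, and $\{u=s\}$ is negligible in $\Om\times(0,T)$. The last two conditions exclude only countably many levels. For $s\in\Sigma$ set
\[
e_k(s,t)=\cE_k(E_{k,s}(t)),\qquad e(s,t)=P_\sigma(\{u(t)<s\}),
\]
\begin{equation}\label{Delta}
\Delta_k(s)=\frac1T\int_0^T\big(e_k(s,t)-e(s,t)\big)\dd t .
\end{equation}
By \eqref{levels} and dominated convergence, $\one_{E_{k,s}(t)}\to\one_{\{u(t)<s\}}$ in $L^1(\Om)$ for almost every $t$, and also in $L^1(\Om\times(0,T))$. (In $\R^d$ these sets either lie in a fixed ball or are all equal to $\R^d$.) Descent and consistency give
\[
e_k(s,t)\le\Phi_k(S_{k,s}(t))\le\Phi_k(\wh{E_s})\le P_\sigma(E_s),
\]
and $e(s,t)\le\liminf_ke_k(s,t)$ for almost every $t$. So $(e(s,\cdot)-e_k(s,\cdot))^+\to0$ in $L^1(0,T)$. Hence \eqref{main} holds as soon as $\limsup_k\Delta_k(s)\le0$. We obtain this from Lemma \ref{lem:select}.

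\medskip
\textbf{Step 2}: a countable cover of $\Sigma$.

Fix $\eta>0$. For an interval $I=(a,b)$ with rational endpoints, set
\[
m_k(I)=\inf\{\Phi_k(S):\wh{E_a}\subset S\subset\wh{E_b}\},\qquad m(I)=\liminf_{k\to\infty}m_k(I),
\]
\begin{equation}\label{class}
\cC_I=\{s\in\Sigma\cap I:P_\sigma(E_s)\le m(I)+\eta\}.
\end{equation}
If $\cC_I$ contains a level $s$, then $m(I)\le P_\sigma(E_s)<\infty$.

The sets $\cC_I$ cover $\Sigma$. Suppose that some $s\in\Sigma$ belongs to none of them, and take intervals $I_\ell=(a_\ell',b_\ell')$ that contain $s$ and shrink to it. We find an increasing sequence $(k_\ell)$ and sets $S_\ell$ with
\[
\wh{E_{a'_\ell}}\subset S_\ell\subset\wh{E_{b'_\ell}},\qquad\Phi_{k_\ell}(S_\ell)\le P_\sigma(E_s)-\eta .
\]
As $\{g=s\}$ is negligible, $\one_{S_\ell}\to\one_{\wh{E_s}}$ in $L^1_{\rm loc}$. This contradicts \eqref{liminf}.

\medskip
\textbf{Step 3}: counting the levels that hide energy.

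Let $s_1<\dots<s_M$ belong to $\cC_I$, with $M\ge2$. We show that
\begin{equation}\label{count}
\limsup_{k\to\infty}\sum_{j=1}^M\Delta_k(s_j)\le M\eta+2m(I).
\end{equation}
The states $S^n_{k,s_j}$ increase with $j$. Let $Z_k^n$ be the function on $\wh\Om$ that counts how many of them do not contain a given point. The set $\{Z_k^n<r\}$ is $S^n_{k,s_j}$ for $j-1<r\le j$, is empty for $r\le0$, and is $\wh\Om$ for $r>M$. So Lemma \ref{lem:mono} applies to $(Z_k^n)_n$, and we use it with $\delta=1$. By \eqref{coarea},
\[
J_k(Z_k(t))\ge\sum_{j=1}^Me_k(s_j,t),\qquad J_k(Z_k^0)\le\sum_{j=1}^MP_\sigma(E_{s_j})\le M(m(I)+\eta).
\]

If $\|V-Z_k^0\|_\infty\le1$, $2\le j\le M-1$ and $j-1<r\le j$, then
\[
\wh{E_{s_{j-1}}}\subset\{V<r\}\subset\wh{E_{s_{j+1}}}.
\]
Using \eqref{coarea} again, we deduce that $J_k^1(Z_k^0)\ge(M-2)m_k(I)$.

As a competitor at time $t$ we take $\wh z$, where $z=\sum_j\one_{\{u(t)\ge s_j\}}$. By \eqref{levels}, the $j$-th contributions to $\wh z$ and to $Z_k(t)$ can differ only where $s_j$ lies in the closed interval between $\wh{u(t)}$ and $U_k(t)$. By \eqref{Uconv}, for $k$ large and all $t$, this interval contains at most one of the $s_j$. So $\|\wh z-Z_k(t)\|_\infty\le1$. Moreover $J_k(\wh z)\le\TV_\sigma(z)\le\sum_je(s_j,t)$. Inequality \eqref{mono} now gives, for $k$ large and all $t$,
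\[
\sum_{j=1}^Me_k(s_j,t)\le\sum_{j=1}^Me(s_j,t)+M(m(I)+\eta)-(M-2)m_k(I).
\]
Averaging in time and letting $k\to\infty$ proves \eqref{count}. Steps 2 and 3 are the hypotheses of Lemma \ref{lem:select}, so the proof is complete. \qed

\section{The Allen--Cahn equation}\label{sec:AC}

Solutions of the Allen--Cahn equation are not the level sets of one function, but they can be ordered, and this is enough for our argument.

Let $\Om$ be a torus and $g\in C^\infty(\Om)$. Let $u$ be the viscosity solution of $\partial_tu=|\nabla u|\,\dv(\nabla u/|\nabla u|)$ with $u(0)=g$. Take $\eps_k\to0$ and set
\[
W(\phi)=\tfrac12(1-\phi^2)^2,\qquad A_k(\phi)=\frac34\int_\Om\Big(\frac{\eps_k}2|\nabla\phi|^2+\frac{W(\phi)}{\eps_k}\Big)\dd x .
\]
For $\min g<s<\max g$, let $\phi_{k,s}$ solve
\[
\partial_t\phi=\Delta\phi-\eps_k^{-2}W'(\phi),\qquad\phi(0)=\tanh(-\sd_{E_s}/\eps_k),
\]
where $\sd$ is the Euclidean signed distance. These solutions take values in $[-1,1]$, they are non-decreasing in $s$, and $A_k(\phi_{k,s}(t))$ is non-increasing in $t$.

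\begin{theorem}\label{th:AC}
There are a subsequence and a countable set $\mathcal N$ such that, for every regular value $s\in(\min g,\max g)\setminus\mathcal N$ of $g$,
\[
\int_0^T\big|A_k(\phi_{k,s}(t))-P(\{u(t)<s\})\big|\dd t\to0 .
\]
\end{theorem}

The proof uses the following known facts.
\begin{itemize}
\item[(F1)] If $s$ is a regular value, then $\phi_{k,s}\to1$ locally uniformly in $\{u<s,\ t>0\}$ and $\phi_{k,s}\to-1$ locally uniformly in $\{u>s,\ t>0\}$ \cite{ESS,BSS}. Also $A_k(\phi_{k,s}(0))\to P(E_s)$, by the coarea formula.
\item[(F2)] If $v_k\to2\one_F-1$ in $L^1(\Om)$, then $\liminf_kA_k(v_k)\ge P(F)$ \cite{Mo}.
\item[(F3)] If $F$ has finite perimeter and $O$ is a neighbourhood of $\partial F$, there are $v_k\in H^1(\Om;[-1,1])$ with $\limsup_kA_k(v_k)\le P(F)$ and, for large $k$, $v_k=2\one_F-1$ outside $O$. This is the recovery sequence of \cite{Mo}, built from smooth level sets of mollifications of $\one_F$ and a truncated profile.
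\end{itemize}

We first adapt Lemma \ref{lem:mono}. Fix $M\ge2$. A \emph{chain} is a family $p=(p_1\le\dots\le p_M)$ in $H^1(\Om;[-1,1])$, completed by $p_0=-1$ and $p_{M+1}=1$. Its energy is $A_k(p)=\sum_{j=1}^MA_k(p_j)$. A chain $v$ is \emph{close} to $p$ if $p_{j-1}\le v_j\le p_{j+1}$ for $1\le j\le M$; this relation is symmetric. Let $R_k(p)$ be the infimum of the energies of the chains close to $p$. For any chain $v$, the formula
\[
(\pi_pv)_j=\max\big(p_{j-1},\min(v_j,p_{j+1})\big)
\]
defines a chain $\pi_pv$ that is close to $p$.

\begin{lemma}\label{lem:AC}
Let $s_1<\dots<s_M$ and $\phi(t)=(\phi_{k,s_j}(t))_j$. For every chain $v$ and every $t\ge0$,
\[
A_k(\phi(t))\le A_k(\pi_{\phi(t)}v)+A_k(\phi(0))-R_k(\phi(0)).
\]
\end{lemma}

\begin{proof}
We start with the exchange identity
\begin{equation}\label{exchAC}
A_k(\pi_pv)+A_k(\pi_vp)=A_k(p)+A_k(v).
\end{equation}
Fix $x\in\Om$ and $r\in(-1,1]$, and let $N_p$ be the number of $j\in\{1,\dots,M\}$ with $p_j(x)<r$. We have $(\pi_pv)_j(x)<r$ exactly when $j\le N_p+1$ and $j\le\max(N_v,N_p-1)$. Hence $N_{\pi_pv}=N_p+T_1(N_v-N_p)$, and by symmetry $N_{\pi_pv}+N_{\pi_vp}=N_p+N_v$. So the two families of $2M$ functions in \eqref{exchAC} take the same values at $x$, with the same multiplicities. Two $H^1$ functions have the same gradient almost everywhere on the set where they agree, and \eqref{exchAC} follows.

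Now consider the implicit Euler scheme with step $\tau<\eps_k^2/2$. It maps $p_j$ to the minimiser $q_j$ of the strictly convex functional
\[
w\mapsto A_k(w)+\frac{3\eps_k}{8\tau}\|w-p_j\|_{L^2}^2 .
\]
By the maximum principle it maps a chain $p$ to a chain $q$. Let $v$ be close to $q$. Then $(\pi_vp)_j$ is the projection of $p_j$ on $[v_{j-1},v_{j+1}]$, an interval that contains $q_j$. So $(\pi_vp)_j$ lies between $p_j$ and $q_j$, and minimality gives $A_k(q)\le A_k(\pi_vp)$. With \eqref{exchAC} we obtain
\[
R_k(p)+A_k(q)\le A_k(p)+A_k(v).
\]
Thus $A_k-R_k$ is non-increasing along the Euler scheme, which proves the lemma with the Euler iterates in place of $\phi(t)$.

For fixed $k$ we have a heat equation whose nonlinearity is Lipschitz on $[-1,1]$. The iterates therefore converge to $\phi(t)$ strongly in $H^1$ as $\tau\to0$. Since $\max$ and $\min$ are continuous on $H^1$, the inequality passes to the limit.
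\end{proof}

\begin{proof}[Proof of Theorem \ref{th:AC}]
We follow Section \ref{sec:sets}. Let $\Sigma$ be the set of regular values $s\in(\min g,\max g)$ such that $\{u=s\}$ is negligible. Define $\Delta_k$ by \eqref{Delta}, with $e_k(s,t)=A_k(\phi_{k,s}(t))$ and $e(s,t)=P(\{u(t)<s\})$. For $s\in\Sigma$, the $e_k(s,\cdot)$ are uniformly bounded, and $e\le\liminf_ke_k$ for almost every $t$ by (F1) and (F2). As before, it suffices to obtain $\limsup_k\Delta_k(s)\le0$.

For $I=(a,b)$ with rational endpoints in $(\min g,\max g)$, set
\[
m_k(I)=\inf\{A_k(v):\phi_{k,a}(0)\le v\le\phi_{k,b}(0)\},\qquad m(I)=\liminf_{k\to\infty}m_k(I),
\]
and define $\cC_I$ by \eqref{class}. If $I$ shrinks to $s\in\Sigma$ while $k\to\infty$, the competitors converge almost everywhere to $2\one_{E_s}-1$. So (F2) shows, as in Step 2, that the $\cC_I$ cover $\Sigma$. By (F1), $m(I)$ is finite when $\cC_I$ is not empty. It remains to prove \eqref{count}.

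Take $s_1<\dots<s_M$ in $\cC_I$, and let $\phi^k(t)=(\phi^k_j(t))_j$ be the corresponding chain of solutions. We have $R_k(\phi^k(0))\ge(M-2)m_k(I)$, so
\begin{equation}\label{initAC}
\limsup_{k\to\infty}\big[A_k(\phi^k(0))-R_k(\phi^k(0))\big]\le M\eta+2m(I).
\end{equation}

Let $4\kappa$ be the smallest gap between the $s_j$. Let $B_k(t)$ be the sum over $j$ of the energy of $\phi^k_j(t)$ in the region $\{|u(t)-s_j|\ge3\kappa\}$. We claim that
\begin{equation}\label{bulk}
\int_{t_0}^TB_k(t)\dd t\to0\qquad\text{for every }t_0>0 .
\end{equation}
Take a smooth $\zeta$ with compact support in $\{u<s_j,\ 0<t\le T\}$, equal to $1$ on $\{u\le s_j-3\kappa,\ t_0\le t\le T\}$. By (F1), for large $k$ the function $w=1-\phi^k_j$ takes values in $[0,1/2]$ on the support of $\zeta$. There it satisfies $\partial_tw-\Delta w+w/\eps_k^2\le0$. Multiplying by $\zeta^2w$ and integrating gives
\[
\int_0^T\!\!\int_\Om\zeta^2\Big(\frac12|\nabla w|^2+\frac{w^2}{\eps_k^2}\Big)\dd x\dd t\le C(\zeta).
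\]
As $W(\phi_j^k)\le2w^2$, the time-integrated energy in this region is $O(\eps_k)$. The region $\{u\ge s_j+3\kappa\}$ is symmetric, and \eqref{bulk} is proved.

Fix a time $t$ at which all the $e(s_j,t)$ are finite. By (F3) there are $v_j^k$ with $\limsup_kA_k(v^k_j)\le e(s_j,t)$ which, for large $k$, equal $1$ on $\{u(t)\le s_j-\kappa\}$ and $-1$ on $\{u(t)\ge s_j+\kappa\}$. They form a chain $v^k$. The function $(\pi_{\phi^k(t)}v^k)_j$ differs from $v_j^k$ in two cases only. Either it equals $\phi^k_{j+1}(t)<v_j^k$, which forces $u(t)<s_j+\kappa$, or it equals $\phi^k_{j-1}(t)>v^k_j$, which forces $u(t)>s_j-\kappa$. Therefore
\[
A_k(\pi_{\phi^k(t)}v^k)\le A_k(v^k)+B_k(t).
\]
Lemma \ref{lem:AC} and \eqref{initAC} give, for almost every $t$,
\[
\limsup_{k\to\infty}\big[A_k(\phi^k(t))-B_k(t)\big]\le\sum_{j=1}^Me(s_j,t)+M\eta+2m(I).
\]
The bracket is bounded above uniformly in $k$ and $t$. We integrate over $(t_0,T)$ using Fatou's lemma and \eqref{bulk}. The interval $(0,t_0)$ contributes at most $Ct_0$ to $\sum_j\Delta_k(s_j)$, so letting $t_0\to0$ proves \eqref{count}. Lemma \ref{lem:select} concludes the proof.
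\end{proof}

\section{Appendix: three lemmas on sequences of functions}

The first lemma is a special case of \cite[Theorem 6.2]{DE}.

\begin{lemma}\label{lem:ascoli}
Let $(X,d_X)$ be a compact metric space and $v_k:[0,T]\to X$. Assume that
\[
d_X(v_k(t),v_k(t'))\le\omega(|t-t'|)+\delta_k,
\]
where $\omega(r)\to0$ as $r\to0$ and $\delta_k\to0$. Then a subsequence of $(v_k)$ converges uniformly to a continuous function.
\end{lemma}

\begin{lemma}\label{lem:seq}
Let $f_k,f:[0,T]\to\R$ satisfy $f_k(t_k)\to f(t)$ whenever $t_k\to t$. Then $f$ is continuous and $f_k\to f$ uniformly.
\end{lemma}

\begin{proof}
Let $t'_\ell\to t$. Since $f_k\to f$ pointwise, there is an increasing sequence $(k_\ell)$ with $|f_{k_\ell}(t'_\ell)-f(t'_\ell)|\le1/\ell$. The hypothesis gives $f_{k_\ell}(t'_\ell)\to f(t)$, so $f$ is continuous. For a continuous limit, the hypothesis is equivalent to uniform convergence \cite[Lemma 6.4]{DE}.
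\end{proof}

\begin{lemma}\label{lem:select}
Let $\Delta_k:\Sigma\to\R$ be functions on a set $\Sigma$. Assume that, for each $\eta>0$, $\Sigma$ is covered by countably many sets $\cC$, each with a constant $C_\cC<\infty$ such that
\[
\limsup_{k\to\infty}\sum_{j=1}^M\Delta_k(s_j)\le M\eta+C_\cC
\]
for all $M\ge2$ and all distinct $s_1,\dots,s_M\in\cC$. Then, along a subsequence, $\limsup_k\Delta_k(s)\le0$ for all but countably many $s\in\Sigma$.
\end{lemma}

\begin{proof}
Fix $\eta$ and a set $\cC$ of the corresponding cover, and start from any subsequence. If some $s_1\in\cC$ has $\limsup_k\Delta_k(s_1)>2\eta$, extract so that $\Delta_k(s_1)>2\eta$ for all $k$. If, along the new subsequence, another point $s_2\in\cC$ has the same property, extract again, and so on. After $M\ge2$ extractions the hypothesis gives $2M\eta\le M\eta+C_\cC$, so the process stops. We then have $\limsup_k\Delta_k\le2\eta$ on $\cC$ except at finitely many points, and further extractions preserve this.

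Do this successively for the countably many pairs $(\eta,\cC)$ with $1/\eta\in\N$, and take the diagonal subsequence. The exceptional points form a countable set.
\end{proof}

\end{document}
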